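\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{question}[lemma]{Question}

\def\p{\mathbf{p}}
\def\q{\mathbf{q}}
\def\I{\mathcal{I}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\T{\mathcal{T}}
\def\W{\mathcal{W}}
\def\C{\mathcal{C}}
\def\D{\mathcal{D}}
\def\V{\mathcal{V}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Var}{Var}

\title{On normal expansions and the local dimension of\\ self-similar measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if an equicontractive iterated function system is exponentially separated, and its self-similar set is an interval satisfying a branching condition, then \emph{every} interior point has a normal coding, and a set of codings of exactly the expected dimension. It follows that for all $\beta\in(1,\frac{1+\sqrt5}{2})$ outside a set of dimension zero, including all rational $\beta$, every $x\in(0,\frac1{\beta-1})$ has a normal $\beta$-expansion, and the Bernoulli convolution has local dimension one at every such $x$. It also follows that every line of irrational slope through the open unit square meets the Sierpi\'nski carpet in a set of dimension $\frac{\log 8}{\log 3}-1$.
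\end{abstract}

\section{Introduction}
A sequence of digits is normal if all blocks of a given length occur in it with the same limiting frequency. Borel showed that the expansion of Lebesgue almost every number in an integer base is normal. Much work has gone into replacing Lebesgue measure by a fractal measure. Baker \cite{Bak} did this for the self-similar measures of equicontractive systems whose contraction ratio is independent of the base, with Bernoulli convolutions as a motivating example. The general self-similar case is due to Algom, Baker and Shmerkin \cite{ABS}, building on \cite{HS}.

In an integer base one cannot go beyond almost every point, because a number has at most two expansions. In a non-integer base, and more generally for a self-similar set with overlaps, a point usually has a continuum of expansions. One may then hope that there are no exceptional points at all: every point should have a normal expansion, and as many expansions as an average point. The second property amounts to a lower bound for a self-similar measure on every ball. In this paper we establish both properties.

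\subsection{Background and statement of results}
Let $\{\varphi_i(x)=\lambda x+t_i\}_{i\in\I}$ be an equicontractive iterated function system (IFS), with $\lambda\in(0,1)$ and $2\le\#\I<\infty$. Put $\chi=-\log\lambda$. For a word $w\in\I^n$ we write $\varphi_w=\varphi_{w_1}\circ\cdots\circ\varphi_{w_n}$ and $x_w=\varphi_w(0)$. The self-similar set $X$ is the image of the map
$$\Pi:\I^{\mathbb N}\to\mathbb R,\qquad \Pi(\omega)=\sum_{n=1}^\infty t_{\omega_n}\lambda^{n-1},$$
and the elements of $\Pi^{-1}(x)$ are the codings of $x$. The self-similar measure $\mu_\p$ of a probability vector $\p$ is the image of $\p^{\mathbb N}$ under $\Pi$.

We give $\I^{\mathbb N}$ the metric in which two sequences whose longest common prefix has length $n$ are at distance $\lambda^n$. Its Hausdorff dimension is then $\log\#\I/\chi$. If $m$ is a shift-invariant probability measure on $\I^{\mathbb N}$, we write $h(m)$ for its entropy, and call $\omega$ generic for $m$ if each word $a$ occurs in $\omega$ with frequency $m[a]$. The normal sequences are those generic for the uniform Bernoulli measure.

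When $X$ is an interval, $\Pi$ maps a space of dimension $\log\#\I/\chi$ onto a space of dimension one. This suggests the following question.

\begin{question}\label{question}
Does every $x\in\Int X$ have a normal coding? Does $\Pi^{-1}(x)$ have dimension $\frac{\log\#\I}{\chi}-1$ for every $x\in\Int X$?
\end{question}

There are two known obstructions. An interior point may have only one coding. Also, exact overlaps may make the fibres uneven: for expansions in a non-integer Pisot base, Feng and Sidorov \cite{FS} showed that Lebesgue almost every point has exponentially fewer expansions than the average. We make one assumption to exclude each obstruction.
\begin{itemize}
\item The IFS is \emph{branching} if $X$ is an interval and every $x\in\Int X$ belongs to $\varphi_u(\Int X)\cap\varphi_v(\Int X)$ for two distinct words $u,v$ of equal length. This forces $\log\#\I>\chi$.
\item The IFS is \emph{exponentially separated} if there is $c>0$ such that, for infinitely many $n$, we have $|x_u-x_v|\ge c^n$ for all distinct $u,v\in\I^n$.
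\end{itemize}

Under exponential separation, Hochman \cite{Hoc} computed the dimension of $\mu_\p$. Shmerkin \cite{Shm} then obtained an \emph{upper} bound for its mass on every ball, which gives $\dim_H\Pi^{-1}(x)\le\log\#\I/\chi-1$ for every $x$ in our setting. Jordan and Rapaport \cite{JR} deduced that an ergodic measure with $h(m)\ge\chi$ projects to a measure of dimension one. These results give no lower bound at a prescribed point.

Lower bounds have mostly been studied for $\beta$-expansions $x=\sum_{n\ge1}\omega_n\beta^{-n}$, $\omega_n\in\{0,1\}$. For $\beta<\frac{1+\sqrt5}2$, Erd\H os, Jo\'o and Komornik \cite{EJK} showed that every $x\in(0,\frac1{\beta-1})$ has a continuum of expansions. Positive lower bounds for their growth rate were given in \cite{FS,Bak2}, but these fall short of the expected rate $2/\beta$. For almost every $\beta<\sqrt2$ the expected rate follows from Solomyak's theorem \cite{Sol}, by writing the Bernoulli convolution as a convolution of two measures with $L^2$ densities. That device is not available when $\beta>\sqrt2$. Concerning digit statistics, Baker \cite{Bak3} and Baker and Kong \cite{BK} determined the range of bases in which every point has a \emph{simply} normal expansion. Erd\H os and Komornik \cite{EK} showed that for $\beta$ close to $1$ every point has an expansion containing all finite words.

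Our main result answers Question \ref{question} under the two assumptions above.

\begin{thm}\label{main}
Let $\{\varphi_i(x)=\lambda x+t_i\}_{i\in\I}$ be branching and exponentially separated, and let $m$ be a shift-invariant probability measure with $h(m)\ge\chi$. Then every $x\in\Int X$ has a coding that is generic for $m$, and
$$\dim_H\{\omega\in\Pi^{-1}(x):\omega\textrm{ is generic for }m\}\ge\frac{h(m)}{\chi}-1,$$
with equality if $m$ is ergodic. Moreover, for every $x\in\Int X$,
$$\dim_H\Pi^{-1}(x)=\frac{\log\#\I}{\chi}-1\quad\textrm{and}\quad\#\{w\in\I^n:x\in\varphi_w(X)\}=(\lambda\#\I)^{n+o(n)}.$$
\end{thm}

The entropy condition is sharp. If $m$ is ergodic and $h(m)<\chi$, then its generic sequences form a set of dimension $h(m)/\chi<1$, and $\Pi$ is Lipschitz. So Lebesgue almost no point has such a coding.

Theorem \ref{main} also determines the largest local dimension of each self-similar measure in the interior of its support. Write $H(\q)=-\sum q_i\log q_i$, and for a positive probability vector $\p$ put
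$$\kappa(\p)=\min\Big\{\sum_{i\in\I}q_i\log\frac{q_i}{p_i}:\ \q\textrm{ a probability vector with }H(\q)\ge\chi\Big\}.$$

\begin{thm}\label{local}
Let the IFS be as in Theorem \ref{main} and let $\p$ be a positive probability vector. Then for every $x\in\Int X$,
$$\limsup_{r\to0}\frac{\log\mu_\p(B(x,r))}{\log r}\le1+\frac{\kappa(\p)}{\chi}.$$
For Lebesgue almost every $x\in X$ the limit exists and equals the right hand side. If $\max_ip_i\le\lambda$, then the limit exists and equals $1$ for every $x\in\Int X$.
\end{thm}

We now check the hypotheses in the two cases mentioned in the abstract.

\begin{example}[Bernoulli convolutions]
Let $\beta\in(1,\frac{1+\sqrt5}2)$ and consider $\{x/\beta,(x+1)/\beta\}$, so that $X=[0,\frac1{\beta-1}]$. The two images of $\Int X$ intersect in $O=(\frac1\beta,\frac1{\beta(\beta-1)})$, and our assumption on $\beta$ says that $1\in O$. Repeated multiplication by $\beta$ therefore carries any point of $(0,\frac1\beta]$ into $O$. Points to the right of $O$ are symmetric. So the IFS is branching.

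It is exponentially separated for all $\beta$ outside a set of Hausdorff dimension zero \cite{Hoc}. It is also exponentially separated whenever $\beta$ is algebraic and not a root of a non-zero polynomial with coefficients in $\{-1,0,1\}$ (see \cite{Hoc}), and so for every rational $\beta$. For all these $\beta$, for example $\beta=3/2$, and for \emph{every} $x\in(0,\frac1{\beta-1})$, we obtain the following.
\begin{enumerate}
\item $x$ has a normal $\beta$-expansion.
\item The expansions of $x$ have $(2/\beta)^{n+o(n)}$ prefixes of length $n$.
\item The unbiased Bernoulli convolution has local dimension $1$ at $x$.
\end{enumerate}
The range of $\beta$ cannot be enlarged. If $\frac{1+\sqrt5}2<\beta<2$, then $(01)^\infty$ is the only expansion of $\frac1{\beta^2-1}$.
\end{example}

\begin{example}[Slices of the Sierpi\'nski carpet]
Consider a line of irrational slope that meets $(0,1)^2$. After a symmetry of the square it has equation $z_1+tz_2=x$, with $t\in(0,1)$ irrational and $x\in(0,1+t)$. The carpet projects to the IFS of maps $x\mapsto(x+i+tj)/3$, where $(i,j)\in\{0,1,2\}^2\setminus\{(1,1)\}$, and $X=[0,1+t]$.

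Call a digit $d=i+tj$ available if $3x-d\in(0,1+t)$. One of the digits $1,2,2+t$ is available when $3x\in(1,3+2t)$, and one of $t,2t,1+2t$ is available when $3x\in(t,2+3t)$. Together with the digits $0$ and $2+2t$, this gives two available digits whenever $3x\in(t,3+2t)$. Any other interior point is carried into this range by repeated use of $0$ or of $2+2t$. So the IFS is branching.

For distinct $u,v\in\I^n$ we have $x_u-x_v=3^{-n}(a+tb)$, with integers $|a|,|b|<3^n$ not both zero. Suppose that for every large $n$ some such pair satisfied $|a+tb|<3^{-3n}$. The fractions $-a/b$ for consecutive $n$ would then differ by less than $3^{-2n-1}$, so they would coincide and $t$ would be rational. Hence the IFS is exponentially separated.

The coding map of the carpet preserves Hausdorff dimension, and it sends $\Pi^{-1}(x)$ onto the slice. Therefore \emph{every line of irrational slope that meets $(0,1)^2$ intersects the carpet in a set of Hausdorff dimension $\frac{\log8}{\log3}-1$.} The upper bound is due to Shmerkin \cite{Shm}. For rational slopes, Manning and Simon \cite{MS} showed that typical slices are strictly smaller.
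\end{example}

We finish this section with some related work and the origins of our method. The local dimensions of typical Bernoulli convolutions were studied by Jordan, Shmerkin and Solomyak \cite{JSS}. Barral and Feng \cite{BF} described the increasing part of the multifractal spectrum under exponential separation, and Theorem \ref{local} concerns the other end of the spectrum. The dimension formula for self-similar measures on the line has recently been announced with no separation assumption \cite{OAI}. We do not know whether exponential separation can be weakened to the absence of exact overlaps in our theorems, and our $o(n)$ terms are not effective.

Our proof uses three existing ideas. Smoothing by the central limit theorem goes back to Hochman \cite{Hoc}. Splitting a measure into fair choices between two points is used by Varj\'u \cite{Var}, and is close to the disintegration in \cite{Bak}. Adding up variances from disjoint blocks of digits is the method of Kittle and Kogler \cite{KK}. The new points are that this smoothing survives when the digits are chosen with feedback, and that feedback can be used to reach a prescribed point at negligible cost in entropy.

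\section{Proof of Theorem \ref{main}}
We fix an IFS and a measure $m$ as in Theorem \ref{main}, and write $h=h(m)$. We use throughout that $x_{vw}=x_v+\lambda^{|v|}x_w$, and that $|x_w|$ is bounded by a constant $C_1$. We begin with a normalisation.

\begin{lemma}\label{normalise}
After an affine change of coordinates, $[-1,1]\subset X$ and there exist $k_0\in\mathbb N$ and $\theta\in(0,1/10)$ with the following properties.
\begin{enumerate}
\item If $n$ is a positive multiple of $k_0$ and $|y|\le1$, then there are two distinct words $w\in\I^n$ with $|y-x_w|\le(1-10\theta)\lambda^n$.
\item For every $x\in\Int X$ there is a word $w$ with $|\varphi_w^{-1}(x)|\le1-10\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $X=[a,b]$, $K_\eta=[a+\eta,b-\eta]$ and $\eta_0=\lambda(b-a)/2$. The sets $\varphi_i(\Int X)$ cover $\Int X$. By compactness there is $\eta\in(0,\eta_0)$ such that $K_{\eta_0}\subset\bigcup_i\varphi_i(\Int K)$, where $K=K_\eta$.

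Each endpoint of $X$ is fixed by some $\varphi_i$. For a point within $\eta_0$ of that endpoint, $\varphi_i^{-1}$ multiplies the distance to the endpoint by $1/\lambda$ and does not carry the point past the middle of $X$. It follows that $K\subset\bigcup_i\varphi_i(\Int K)$, and that every point of $\Int X$ lies in $\varphi_w(\Int K)$ for some $w$.

Using these two facts to extend the words given by the branching condition, we see that each $y\in K$ lies in $\varphi_u(\Int K)\cap\varphi_v(\Int K)$ for distinct words $u,v$ of equal length. By compactness this length can be bounded, and by extending again it can be taken to be a constant $k_0$. By compactness once more, $\Int K$ can be replaced here by a slightly smaller closed interval. We choose coordinates with $K=[-1,1]$ and iterate.
\end{proof}

We fix a Borel choice of the two words in item 1, and call them the \emph{safe words} of length $n$ for $y$.

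To measure the statistics of a word $w$, let $N_a(w)$ be the number of occurrences of $a$ in $w$ read cyclically, and set
$$\Delta(w)=\sum_{k\ge1}2^{-k-1}\sum_{a\in\I^k}\big|N_a(w)-|w|\,m[a]\big|,\qquad\T_n(\epsilon)=\{w\in\I^n:\Delta(w)\le\epsilon n\}.$$
A sequence is generic for $m$ if and only if its prefix of length $n$ has $\Delta=o(n)$. We have $\Delta(w)\le|w|$. Each junction between words affects at most $k-1$ windows of length $k$, so
\begin{equation}\label{concat}
\Delta(w^1\cdots w^r)\le\Delta(w^1)+\cdots+\Delta(w^r)+r.
\end{equation}

It is a standard consequence of the Shannon--McMillan--Breiman theorem and the ergodic decomposition that $\liminf\frac1n\log\#\T_n(\epsilon)\ge h$, for any invariant measure. We apply this, with tolerance $\epsilon/2$, to the mixture of $m$ and the uniform Bernoulli measure with weights $1-\epsilon/2$ and $\epsilon/2$. This mixture has entropy at least $h$ and greater than $\chi$. So for each $\epsilon\in(0,1)$ there is $h'$ with
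\begin{equation}\label{typical}
h'>\max\{\chi,h-\epsilon\}\quad\textrm{and}\quad\#\T_M(\epsilon)\ge e^{h'M}\textrm{ for all large }M.
\end{equation}

The lower bound in Theorem \ref{main} is proved in three parts. First we show that if digits are chosen at random, with feedback from a slightly blurred view of the current position, then this position has a regular density at most times. Next we use feedback to build a nearly $m$-typical process that projects exactly to Lebesgue measure, which shows that most points have many typical codings. Finally we use feedback again to pass from most points to every point.

\subsection{Smoothing in the presence of feedback}
Fix a smooth even probability density $\psi$, supported in $[-1,1]$ and non-increasing on $[0,1]$. Put $\psi_\delta(y)=\delta^{-1}\psi(y/\delta)$ and $\Lambda=\|\psi'\|_1/\theta\ge1$. Let $T\in\mathbb N$ be such that $\rho:=\lambda^T\le1/2$.

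Consider random variables $Z_0,(Z_1,U_1),(Z_2,U_2),\ldots$, where each label $Z_n$ takes finitely many values and $U_n\in\I^T$. Let $\F_n$ be generated by those of index at most $n$. Define the position and the blurred position by
$$Y_n=x_{U_1\cdots U_n}\quad(Y_0=0),\qquad\hat Y_n=Y_n+\theta\rho^{n+1}\xi_n,$$
where $\xi_n$ has density $\psi$ and is independent of $\F_n$. We call this a \emph{steered process with step $T$} if the following hold.
\begin{enumerate}
\item[(S1)] For each $n$, the law of $(Z_{n+1},U_{n+1})$ given $\F_n$ and $\xi_n$ is a Borel function of $(Z_n,\hat Y_n)$.
\item[(S2)] Given $Z_n$, the position $Y_n$ lies in an interval of length $2\rho^n$.
\item[(S3)] For $a<b$, conditionally on any atom of $\F_a$, the Shannon entropy satisfies $H(U_{a+1},\ldots,U_b\mid Z_b)\ge(b-a)\log2$.
\end{enumerate}
We extend the function in (S1) arbitrarily to all real values of $\hat Y_n$. Averaging over $\xi_n$ shows that the law of $(Z_{n+1},U_{n+1})$ given $\F_n$ is a probability vector $P_n(Z_n,Y_n)$, where
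\begin{equation}\label{lip}
\|P_n(z,y)-P_n(z,y')\|_{\ell^1}\le\Lambda\rho^{-n-1}|y-y'|\qquad\textrm{for all }y,y'\in\mathbb R.
\end{equation}
Let $f_{n,z}$ be the density of $\rho^{-n}\hat Y_n$ given $Z_n=z$. Trivially $\|f_{n,z}'\|_1\le\Lambda/\rho$. The next proposition improves this, on average, to a bound that does not depend on $T$.

\begin{prop}\label{smooth}
For each $T$ there is $N_0$ such that every steered process with step $T$ satisfies
$$\frac1N\sum_{n=0}^{N-1}\EE\|f'_{n,Z_n}\|_1\le3\Lambda\qquad\textrm{for all }N\ge N_0.$$
\end{prop}

\begin{proof}
Suppose not. Then there is a sequence of steered processes with step $T$ for which the inequality fails at times $N=N_i\to\infty$. Constants below may depend on $T$, but not on the process.

\medskip\noindent\emph{Step 1: a block of digits creates variance at much finer scales.}
Let $\D_l$ be the partition of $\mathbb R$ into dyadic intervals whose common length lies in $(\rho^l/2,\rho^l]$. For $a<b\le l$ put $W=Y_b-Y_a$ and
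$$v(a,b,l)=\rho^{-2l}\,\EE\big[\Var\big(W\mid\F_a,Z_b,\D_l(W)\big)\,\big|\,\F_a\big]\in[0,1].$$
The partitions are nested, so
\begin{equation}\label{mono}
v(a,b,l+1)\le\rho^{-2}v(a,b,l).
\end{equation}

Appending a common suffix to two words does not change $x_u-x_v$. So exponential separation gives an integer $R\ge2$ and infinitely many $L$ such that $|x_u-x_v|>\rho^{RL}$ for all distinct $u,v\in\I^{TL}$. Call such $L$ admissible. Define $\gamma\in(0,1/4]$ by $\gamma\log(1/\rho)=\frac14\log2$. We claim that there is $c_1>0$ such that, for large admissible $L$ and $b=a+L$,
\begin{equation}\label{total}
\sum_{b+\gamma L\le l<a+RL}v(a,b,l)\ge c_1L.
\end{equation}

To see this, condition on an atom of $\F_a$ and let $l_0=b+\lceil\gamma L\rceil$. The interval $\D_{a+RL}(W)$ determines $U_{a+1},\ldots,U_b$, so (S3) and (S2) give respectively
$$H(\D_{a+RL}(W)\mid Z_b)\ge L\log2,\qquad H(\D_{l_0}(W)\mid Z_b)\le\log(6\rho^{b-l_0})=\tfrac14L\log2+O(1).$$
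Any bounded random variable $S$ satisfies $H(\lfloor S/\delta\rfloor)\le4+2\delta^{-2}\Var S$. This is Gibbs' inequality with weights $e^{-(k-\EE S/\delta)^2}$, $k\in\mathbb Z$, whose sum is at most $1+\sqrt\pi$. Hence for $g\in\mathbb N$,
$$H(\D_{l+g}(W)\mid Z_b,\D_l(W))\le4+8\rho^{-2g}v(a,b,l).$$
Fix $g\ge16R/\log2$ and sum over those $l\in\{l_0,l_0+g,\ldots\}$ with $l<a+RL$. The left hand sides add up to at least $\frac34L\log2-O(1)$, and the constants $4$ add up to at most $\frac14L\log2+4$. This proves \eqref{total}.

\medskip\noindent\emph{Step 2: most scales receive variance from many blocks.}
Choose large admissible $L_1<L_2<\cdots$ with $\gamma L_{j+1}>RL_j$. Given $l\ge0$, let $a_j$ be the largest multiple of $RL_j$ not exceeding $l$, and let $b_j=a_j+L_j$. Call $j$ \emph{active} for $l$ if $l\ge b_j+\gamma L_j$. Put $v_j(l)=v(a_j,b_j,l)$ if $j$ is active, and $v_j(l)=0$ otherwise.

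An active block $(a_j,b_j]$ lies in $(l-RL_j,l-\gamma L_j]$. So the active blocks are disjoint, and those with larger $j$ come earlier. By \eqref{total} and \eqref{mono}:
\begin{enumerate}
\item[(i)] the sum of $v_j(l)$ over any $2RL_j$ consecutive values of $l$ is at least $c_1L_j$;
\item[(ii)] $v_j(l+1)\le\rho^{-2}v_j(l)$, except when $l$ lies in one residue class modulo $RL_j$.
\end{enumerate}

For the $i$-th process, choose $l$ uniformly from $\{0,\ldots,N_i-1\}$ and independently of the process, and form the random array $(v_j(l+r))_{j\ge1,r\ge0}$. After passing to a subsequence, these arrays converge in law to an array $(\bar v_j(r))$ with entries in $[0,1]$. The limit is stationary in $r$ and satisfies (i). By (ii),
$$\PP\big(\bar v_j(r+1)>\rho^{-2}\bar v_j(r)\big)\le1/(RL_j).$$
Let $E_r$ be the event that $\bar v_j(r)\to0$ as $j\to\infty$. The Borel--Cantelli lemma gives $E_r\subset E_{r+1}$ up to a null set. These events have equal probability, so they all agree with $E_0$ up to null sets. Stationarity now shows that $\EE[\bar v_j(r)1_{E_0}]$ does not depend on $r$, and (i) yields
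$$\EE[\bar v_j(0)1_{E_0}]\ge\frac{c_1}{2R}\,\PP(E_0).$$
The left hand side tends to zero by dominated convergence. Therefore $\PP(E_0)=0$, and we may fix $c>0$ such that
\begin{equation}\label{io}
\PP\big(\bar v_j(0)>c\textrm{ for infinitely many }j\big)>1-\rho/4.
\end{equation}

\medskip\noindent\emph{Step 3: resampling the blocks.}
Let $D,Q,j_0\le j_1$ be positive integers, to be chosen later, with $\gamma L_{j_0}\ge D$. Fix one of the processes and a time $n\ge\lceil\gamma L_{j_0}\rceil$, and put
$$l=n+D,\qquad k=l-\lceil\gamma L_{j_0}\rceil\le n,\qquad\delta=\theta\rho^{n+1}.$$
Every active block with $j\ge j_0$ ends by time $k$. For a pair $(Z,Y)$ taking finitely many values, define
$$\V(Z,Y)=\rho^n\sum_z\Big\|\sum_y\PP(Z=z,Y=y)\,\psi_\delta'(\cdot-y)\Big\|_1.$$
Then $\EE\|f'_{n,Z_n}\|_1=\V(Z_n,Y_n)$. As a function of the law of $(Z,Y)$, the quantity $\V$ is convex, is bounded by $\Lambda/\rho$, and is $\Lambda/\rho$-Lipschitz for the $\ell^1$ distance. In this step we bound $\V(Z_k,Y_k)$.

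Go through $j=j_1,j_1-1,\ldots,j_0$ in turn, and \emph{select} $j$ if $v_j(l)>c$ and fewer than $Q$ indices have been selected so far. For active $j$ this decision is $\F_{a_j}$-measurable. Let $q_n$ be the probability that fewer than $Q$ indices are selected in total.

For selected $j$, put $W_j=Y_{b_j}-Y_{a_j}$. Using fresh randomness, draw $W_j'$ from the law of $W_j$ given $\F_{a_j}$, $Z_{b_j}$ and $\D_l(W_j)$, and put $d_j=W_j'-W_j$. For other $j$ put $d_j=0$. Note that $|d_j|\le\rho^l$. Let $\zeta_j\in\{0,1\}$ be independent fair coins, and set
$$\tilde Y=Y_k+\sum_{j=j_0}^{j_1}\zeta_jd_j.$$
For active $j$, let $\G_j$ be generated by $\F_{a_j}$ and the variables $d_{j'},\zeta_{j'}$ with $j'>j$.

We first show that
\begin{equation}\label{swap}
\|\mathrm{law}(Z_k,\tilde Y)-\mathrm{law}(Z_k,Y_k)\|_{\ell^1}\le2\Lambda Q\rho^{l-k}.
\end{equation}
Remove the terms $\zeta_jd_j$ one at a time, starting with the smallest $j$. When we come to an active $j$, write $b=b_j$ and condition on $\G_j$, which fixes all the other remaining terms. Let $\Gamma(z,y)$ be the law of $(Z_k,Y_k-Y_b)$ for the chain started from $(Z_b,Y_b)=(z,y)$. Two copies of the chain keep the same difference in position for as long as they make the same choices, so \eqref{lip} gives
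$$\|\Gamma(z,y)-\Gamma(z,y')\|_{\ell^1}\le\sum_{t=b}^{k-1}\Lambda\rho^{-t-1}|y-y'|\le2\Lambda\rho^{-k}|y-y'|.$$
By construction, $(Z_b,Y_b+\zeta_jd_j)$ has the same conditional law as $(Z_b,Y_b)$. So if the continuation after time $b$ were drawn from $\Gamma(Z_b,Y_b+\zeta_jd_j)$ instead of $\Gamma(Z_b,Y_b)$, the pair $(Z_k,Y_k+\zeta_jd_j)$ would have exactly the conditional law of $(Z_k,Y_k)$. Removing the $j$-th term therefore changes the law by at most $2\Lambda\rho^{l-k}\PP(j\textrm{ is selected})$. Summing over $j$ proves \eqref{swap}.

Next let $e_j=\rho^{-2l}d_j^2\in[0,1]$. If $j$ is selected then $\EE[e_j\mid\G_j]=2v_j(l)>2c$. The sum of $e_j-\EE[e_j\mid\G_j]$ over active $j$ is a sum of martingale differences, with second moment at most $Q$. By Chebyshev's inequality, outside an event of probability at most $q_n+1/(c^2Q)$ we have
\begin{equation}\label{var}
\sum_jd_j^2\ge cQ\rho^{2l}.
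\end{equation}

Now condition on everything except the coins, and suppose that \eqref{var} holds. We use Lindeberg's method. By Taylor's theorem, replacing $\zeta_jd_j$ by a Gaussian with the same mean and variance changes the convolution of the law of $\tilde Y$ with $\psi_\delta'$ by at most $|d_j|^3\|\psi_\delta^{(4)}\|_1$ in $L^1$. After all the replacements we have a Gaussian of standard deviation $s\ge\frac12\sqrt{cQ}\rho^l$, and the derivative of its density has $L^1$ norm at most $1/s$. Combining this with \eqref{swap} and the properties of $\V$, we get
\begin{equation}\label{atk}
\V(Z_k,Y_k)\le\frac{2\rho^{-D}}{\sqrt{cQ}}+C_2Q\rho^{3D}+\frac\Lambda\rho\Big(q_n+\frac1{c^2Q}+2\Lambda Q\rho^{\gamma L_{j_0}}\Big),
\end{equation}
where $C_2=(\theta\rho)^{-4}\|\psi^{(4)}\|_1$.

\medskip\noindent\emph{Step 4: from time $k$ to time $n$.}
Since $Y_{t+1}=Y_t+\rho^tx_{U_{t+1}}$, the triangle inequality and a change of variable give
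$$\V(Z_{t+1},Y_{t+1})\le\rho^n\sum_z\int\Big\|\sum_y\PP(Z_t=z,Y_t=y)\,\psi_\delta'(y'-y)\,P_t(z,y)\Big\|_{\ell^1}dy'.$$
If $P_t(z,y)$ is replaced by the probability vector $P_t(z,y')$, the right hand side becomes $\V(Z_t,Y_t)$. By \eqref{lip} and the identity $\int|y\psi_\delta'(y)|\,dy=1$, this replacement costs at most $\Lambda\rho^{n-t-1}$. Summing over $k\le t<n$ yields
\begin{equation}\label{propagate}
\V(Z_n,Y_n)\le\V(Z_k,Y_k)+2\Lambda.
\end{equation}

It remains to choose the parameters. Take $Q=\lceil\rho^{-5D/2}\rceil$, with $D$ so large that the terms in \eqref{atk} involving neither $q_n$ nor $j_0$ add up to less than $1/4$. Then take $j_0$ so large that $\gamma L_{j_0}\ge D$ and the term involving $j_0$ is less than $1/4$. By \eqref{io} there is $j_1$ such that, with probability greater than $1-\rho/4$, at least $Q$ indices $j\in[j_0,j_1]$ have $\bar v_j(0)>c$. This is an open condition on the array. So for the $i$-th process, the average of $q_n$ over $n<N_i$ is at most $\rho/4+o(1)$. Now \eqref{atk} and \eqref{propagate} give
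$$\frac1{N_i}\sum_{n<N_i}\EE\|f'_{n,Z_n}\|_1\le2\Lambda+\frac\Lambda4+\frac12+o(1).$$
This is less than $3\Lambda$ for large $i$, which is a contradiction.
\end{proof}

\subsection{Steering towards Lebesgue measure}
Let $K_0=[-1+2\theta,1-2\theta)$. We show that most points of $K_0$ have the expected number of typical words above them.

\begin{prop}\label{most}
For every $\epsilon\in(0,1)$ there is $\alpha>\max\{0,h-\chi-\epsilon\}$ such that the following holds for arbitrarily large multiples $N$ of $k_0$. There is a finite union of intervals $G\subset K_0$, with $\mathrm{Leb}(K_0\setminus G)\le\epsilon$, such that every $y\in G$ satisfies $|y-x_w|\le(1-8\theta)\lambda^N$ for at least $e^{\alpha N}$ words $w\in\T_N(\epsilon)$.
\end{prop}

\begin{proof}
Let $h'$ be given by \eqref{typical} for $\epsilon/2$, and fix $\alpha$ with $\max\{0,h-\chi-\epsilon\}<\alpha<h'-\chi$. We choose $\eta>0$ small, then $M_0$ large in terms of $\eta$, and then $M$ large in terms of $\eta$ and $M_0$. Both $M_0$ and $M$ are multiples of $k_0$. Put
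$$T=M_0+M,\qquad\rho=\lambda^T,\qquad\W=\T_M(\epsilon/2).$$
Let $\C_n$ be the partition of $K_0$ into half-open intervals of equal length, their number being a power of two and their length lying in $(\theta\rho^n/2,\theta\rho^n]$. Each element of $\C_n$ is a union of $\nu_n\le2/\rho$ elements of $\C_{n+1}$, which we call its children.

We construct inductively a steered process in which $Z_n$ is \emph{uniformly distributed} on $\C_n$, $Z_{n+1}$ is a child of $Z_n$, and
\begin{equation}\label{inv}
|y-Y_n|\le(1-8\theta)\rho^n\qquad\textrm{for all }y\in Z_n\textrm{ and }n\ge1.
\end{equation}
Let $Z_0$ be uniform on $\C_0$. Suppose that the process is defined up to time $n$, and condition on $Z_n=Z$. By \eqref{inv}, or by the definition of $K_0$ if $n=0$, we have $|y-\hat Y_n|\le\rho^n$ for all $y\in Z$. There are two kinds of move.

\emph{A safe move} with target $\pi$, where $\pi$ is a probability vector on the children of $Z$. Choose $Z_{n+1}$ according to $\pi$, and let $z$ be its centre. Choose $U_{n+1}$ uniformly from the two safe words of length $T$ for $\rho^{-n}(z-\hat Y_n)$. Then $|z-Y_{n+1}|\le(1-9\theta)\rho^{n+1}$, so \eqref{inv} holds at time $n+1$.

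\emph{A free move.} Let $Z^\circ$ be obtained from $Z$ by removing an interval of length $(C_1+2)\lambda^{M_0}\rho^n$ from each end, and choose $y\in Z^\circ$ uniformly. Let $v(s)$ denote the first safe word of length $M_0$ for $s$, and take $v=v(\rho^{-n}(y-\hat Y_n))$. Choose $u\in\W$ uniformly and independently, and set $U_{n+1}=vu$. The point $Y'=\hat Y_n+\rho^nx_{vu}$ is within $(C_1+1)\lambda^{M_0}\rho^n$ of $y$, so it lies in $Z$. Let $Z_{n+1}$ be the child containing it. Every point of $Z_{n+1}$ is within $2\theta\rho^{n+1}$ of $Y_{n+1}$, so \eqref{inv} again holds.

We bound the density of $Y'$ given $Z_n=Z$. Write $f=f_{n,Z}$ and $\ell=\rho^{-n}|Z^\circ|$. The joint density of $A=\rho^{-n}\hat Y_n$ and $s=\rho^{-n}(y-\hat Y_n)$ is at most $\ell^{-1}f(A)1_{[-1,1]}(s)$. Since $|x_{v(s)}-s|\le\lambda^{M_0}$, the density of $A+x_v$ at any point $z$ is at most
\begin{align*}
\frac1\ell\int_{-1}^1f(z-x_{v(s)})\,ds&\le\frac1\ell\int_{\mathbb R}\Big(f(z-s)+\int_{|s'-s|\le\lambda^{M_0}}|f'(z-s')|\,ds'\Big)ds\\
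&=\frac{1+2\lambda^{M_0}\|f'\|_1}{\ell}.
\end{align*}
Adding the independent variable $\lambda^{M_0}x_u$ preserves this bound.

Call $Z$ \emph{regular} if $\|f_{n,Z}'\|_1\le\lambda^{-M_0/2}$. If $Z$ is regular and $M_0$ is large in terms of $\eta$, then $Y'$ has density at most $(1+\eta)/|Z|$. So the probability $r(Z')$ that a free move produces the child $Z'$ is at most $(1+\eta)/\nu_n$. We now specify the transition.
\begin{itemize}
\item If $Z$ is not regular, make a safe move with the uniform target.
\item If $Z$ is regular, make a free move with probability $1/(1+\eta)$. Otherwise make a safe move with target $\pi(Z')=\eta^{-1}\big((1+\eta)/\nu_n-r(Z')\big)$, which is a probability vector.
\end{itemize}
In both cases each child has probability exactly $1/\nu_n$ given $Z_n=Z$. This completes the induction.

Conditions (S1) and (S2) are clear. For (S3), we claim that on every atom of $\F_n$,
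$$H(Z_{n+1},U_{n+1})\ge\log\nu_n+\log2.$$
If $Z_n$ is not regular, then given $\hat Y_n$ this pair is uniform on $2\nu_n$ values. If $Z_n$ is regular, the choice of $u$ alone contributes at least $h'M/(1+\eta)$. This exceeds $\chi T+\log4\ge\log(2\nu_n)$ when $\eta$ is small and $M$ is large, which proves the claim. Now sum over $a\le n<b$. The label $Z_b$ determines the earlier labels, and takes at most $\nu_a\cdots\nu_{b-1}$ values given $Z_a$. So the chain rule gives (S3).

By Proposition \ref{smooth} and Markov's inequality, for large $n$ the expected number of safe moves among the first $n$ is at most $(3\Lambda\lambda^{M_0/2}+\eta)n\le2\eta n$. Here it is essential that $\Lambda$ does not depend on $T$. Let $E$ be the event that there are at most $\sqrt\eta\,n$ safe moves, so that $\PP(E)\ge1-2\sqrt\eta$. Let $G$ be the union of those $Z\in\C_n$ with $\PP(E\mid Z_n=Z)\ge1/2$. As $Z_n$ is uniform, $\mathrm{Leb}(K_0\setminus G)\le8\sqrt\eta\le\epsilon$.

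Put $N=nT$. On $E$, inequality \eqref{concat} gives
$$\Delta(U_1\cdots U_n)\le n\big(\epsilon M/2+M_0+\sqrt\eta\,T+2\big)\le\epsilon N.$$
There are at most $2^n$ patterns of free and safe moves. So for any word $w$, the probability that $E$ occurs and $U_1\cdots U_n=w$ is at most $2^n(\#\W)^{-(1-\sqrt\eta)n}$. On the other hand, if $Z\in\C_n$ is contained in $G$, then $\PP(E,\,Z_n=Z)\ge1/(2\#\C_n)\ge\theta\rho^n/8$. The number of words that occur on this event is therefore at least
$$\frac\theta8\,2^{-n}e^{-\chi Tn}e^{(1-\sqrt\eta)h'Mn}\ge e^{\alpha N},$$
provided $\eta$ is small and $M$ and $n$ are large. By \eqref{inv}, each of these words has the required property for every $y\in Z$.
\end{proof}

\subsection{Steering towards a given point}
We now remove the exceptional set from Proposition \ref{most}.

\begin{prop}\label{every}
For every $\epsilon>0$ there are arbitrarily large $N$ with the following property. Whenever $|x|\le1-7\theta$, there are at least $\max\{1,e^{(h-\chi-\epsilon)N}\}$ words $w\in\T_N(\epsilon)$ with $|\varphi_w^{-1}(x)|\le1-7\theta$.
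\end{prop}

\begin{proof}
Let $\eta>0$ be small. Apply Proposition \ref{most} with $\eta$ in place of $\epsilon$, to obtain $\alpha$, a length $T$ and a set $G$. We take $T\ge1/\eta$ so large that $\rho=\lambda^T\le1/2$ and $e^{\alpha T}\ge2$. Note that $\alpha\le\log\#\I$.

Given $x$, we define a steered process with constant labels such that $|x-Y_n|\le(1-7\theta)\rho^n$ for all $n$. This holds for $n=0$. If it holds for $n$, then $s_n=\rho^{-n}(x-\hat Y_n)$ lies in $K_0$. If $s_n\in G$, choose $U_{n+1}$ uniformly from the words $w\in\T_T(\eta)$ with $|s_n-x_w|\le(1-8\theta)\rho$. If $s_n\notin G$, choose it uniformly from the two safe words of length $T$ for $s_n$. In either case
$$|x-Y_{n+1}|\le(1-8\theta)\rho^{n+1}+\theta\rho^{n+1}=(1-7\theta)\rho^{n+1}.$$
Conditions (S1) and (S2) are clear, and (S3) holds because each choice is uniform among at least two words.

The density of $s_n$ is a reflected translate of the density $f_n$ of $\rho^{-n}\hat Y_n$, so it is bounded by $\|f_n'\|_1$. Hence $\PP(s_n\notin G)\le\eta\|f_n'\|_1$. By Proposition \ref{smooth} there is $n_0$, independent of $x$, such that for $n\ge n_0$ the expected number of times $t<n$ with $s_t\notin G$ is at most $3\Lambda\eta n$. So with probability at least $1/2$ there are at most $6\Lambda\eta n$ such times.

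Put $N=nT$. On this event \eqref{concat} gives $\Delta(U_1\cdots U_n)\le(2+6\Lambda)\eta N$. As in the previous proof, any one word arises on this event with probability at most $2^ne^{-(1-6\Lambda\eta)\alpha N}$. So at least $2^{-n-1}e^{(1-6\Lambda\eta)\alpha N}$ words arise, and certainly at least one does. Since $\alpha>h-\chi-\eta$ and $n\le\eta N$, the result follows when $\eta$ is small in terms of $\epsilon$.
\end{proof}

\subsection{Completing the proof}
The upper bounds come from the following theorem of Shmerkin.

\begin{thm}[{\cite[Theorem 6.2]{Shm}}]\label{shm}
Suppose that $\{\lambda x+t_i\}_{i\in\I}$ is exponentially separated and that $\max_ip_i\le\lambda$. Then for every $\epsilon>0$ there is $C$ such that $\mu_\p(B(y,r))\le Cr^{1-\epsilon}$ for all $y\in\mathbb R$ and $r\in(0,1]$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Let $x\in\Int X$. For each $j\ge1$ let $N_j\ge j$ be given by Proposition \ref{every} with $\epsilon=1/j$, and choose $r_j\in\mathbb N$ with $r_jN_j\ge jN_{j+1}$. We build a random sequence $\omega$. Start with a word given by item 2 of Lemma \ref{normalise}. Then append $r_1$ blocks of length $N_1$, then $r_2$ blocks of length $N_2$, and so on. If $w$ is the word built so far, the next block is chosen uniformly from those that Proposition \ref{every} provides for the point $\varphi_w^{-1}(x)$.

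The points $\varphi_w^{-1}(x)$ stay in $[-1,1]$, so $\Pi(\omega)=x$. The block containing position $n$ has length $o(n)$. Together with \eqref{concat}, this shows that every prefix $w\in\I^n$ that can occur satisfies
\begin{equation}\label{tree}
\Delta(w)=o(n)\qquad\textrm{and}\qquad\PP(\omega\textrm{ begins with }w)\le e^{-(h-\chi)n+o(n)},
\end{equation}
uniformly in $w$. So $\omega$ is always generic for $m$, and the mass distribution principle gives the lower bound $h/\chi-1$ for the dimension.

Taking $m$ to be the uniform Bernoulli measure, \eqref{tree} also gives the lower bounds in the last assertion of the theorem. For the upper bounds, let $\p$ be uniform. The sets $\varphi_w(X)$ with $w\in\I^n$ that contain $x$ all lie in $B(x,2|X|\lambda^n)$. By Theorem \ref{shm} there are at most $(\#\I)^n\lambda^{n-o(n)}$ such words, and their cylinders cover $\Pi^{-1}(x)$.

Finally suppose that $m$ is ergodic, and let $\epsilon>0$. By the Shannon--McMillan--Breiman theorem, for some $L\ge1/\epsilon$ there is $\W\subset\I^L$ whose cylinders have total measure greater than $1-\epsilon$, with $\#\W\le e^{(h+\epsilon)L}$. As $h\ge\chi$, we may enlarge $\W$ so that also $\#\W\ge\lambda^{-L}$. The IFS $\{\varphi_u\}_{u\in\I^L}$ is exponentially separated, and Theorem \ref{shm} applies to it with the weights
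$$p_u=\tfrac12\big(1_\W(u)/\#\W+(\#\I)^{-L}\big)\le\lambda^L.$$

Let $\omega\in\Pi^{-1}(x)$ be generic for $m$, and let $n$ be large. By averaging over the $L$ possible offsets, $\omega$ begins with $vu_1\cdots u_n$, where $|v|<L$, each $u_i\in\I^L$, and at most $2\epsilon n$ of the $u_i$ lie outside $\W$. Then
$$p_{u_1}\cdots p_{u_n}\ge2^{-n}e^{-(h+\epsilon)nL}(\#\I)^{-2\epsilon nL}\qquad\textrm{and}\qquad\varphi_v^{-1}(x)\in\varphi_{u_1\cdots u_n}(X).$$
By Theorem \ref{shm}, there are at most $e^{(h-\chi+O(\epsilon))nL}$ such words $vu_1\cdots u_n$ when $n$ is large. Every generic coding of $x$ begins with one of them for all large $n$. So these codings form a set of dimension at most $h/\chi-1+O(\epsilon)$, and we let $\epsilon\to0$.
\end{proof}

\section{Proof of Theorem \ref{local}}
Let $\q$ attain the minimum in the definition of $\kappa(\p)$, and let $x\in\Int X$. Apply \eqref{tree} with $m=\q^{\mathbb N}$. We obtain at least $e^{(H(\q)-\chi)n-o(n)}$ words $w\in\I^n$ with $x\in\varphi_w(X)$, and each has weight
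$$p_w:=p_{w_1}\cdots p_{w_n}=\exp\Big(n\sum_iq_i\log p_i+o(n)\Big).$$
Therefore
$$\mu_\p(B(x,2|X|\lambda^n))\ge e^{-(\chi+\kappa(\p))n-o(n)},$$
which proves the first assertion. If $\max_ip_i\le\lambda$, then $H(\p)\ge\chi$ and so $\kappa(\p)=0$. The last assertion then follows from Theorem \ref{shm}.

It remains to prove the reverse inequality for Lebesgue almost every $x$. There is a constant $C$ such that
$$\mu_\p(B(x,\lambda^n))\le\sum_{w\in\I^n}p_w1_{B(x_w,C\lambda^n)}(x).$$
Fix $\epsilon>0$, and define $\kappa_\epsilon$ as we defined $\kappa(\p)$, but with the constraint $H(\q)\ge\chi-\epsilon$. We group the words by their vector $\q$ of digit frequencies. There are at most $(n+1)^{\#\I}$ groups. The group of $\q$ has at most $e^{nH(\q)}$ words, and total weight at most $\exp(-n\sum_iq_i\log(q_i/p_i))$.

The balls belonging to groups with $H(\q)<\chi-\epsilon$ have total length at most $e^{-\epsilon n+o(n)}$. So almost every $x$ lies in none of them when $n$ is large. The remaining part of the sum has integral at most $e^{-(\chi+\kappa_\epsilon)n+o(n)}$. By Markov's inequality and the Borel--Cantelli lemma, almost every $x$ satisfies
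$$\mu_\p(B(x,\lambda^n))\le e^{-(\chi+\kappa_\epsilon-\epsilon)n}\qquad\textrm{for all large }n.$$
By compactness $\kappa_\epsilon\to\kappa(\p)$ as $\epsilon\to0$, and the theorem follows. \qed

\end{document}
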